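# Every convex domain in $\mathbb C^n$ embeds properly in $\mathbb C^{n+1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every convex domain in $\mathbb C^n$ is biholomorphic to a closed complex hypersurface in $\mathbb C^{n+1}$. In particular, the least dimension of a Euclidean space in which the $n$-ball or the $n$-polydisc embeds properly is $n+1$.

## 1. Introduction

What is the least $N$ for which the unit ball of $\mathbb C^n$ admits a proper holomorphic embedding into $\mathbb C^N$? The following is known.

* The disc embeds in $\mathbb C^2$. This is due to Kasahara and Nishino; see also Alexander [Al].
* For $n\ge2$, every $n$-dimensional Stein manifold embeds in $\mathbb C^{[3n/2]+1}$, by Eliashberg–Gromov [EG] and Schürmann [Sc]; see the survey [F2]. To my knowledge this was also the best bound for the ball and the polydisc. For $n=2$ it gives $\mathbb C^4$.
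* Globevnik [Gl] embedded certain small perturbations of the $n$-polydisc in $\mathbb C^{n+1}$. His domains are produced by the construction and are not prescribed.

In one variable, the Riemann mapping theorem corrects a change of domain. No such correction is available for $n\ge2$. We obtain codimension one for a prescribed domain.

**Theorem 1.** *Every convex domain $D\subset\mathbb C^n$, $n\ge2$, admits a proper holomorphic embedding into $\mathbb C^{n+1}$. The map $z\mapsto(z,0)$ can be approximated by such embeddings, uniformly on compact subsets of $D$.*

No boundedness or boundary regularity is assumed. The theorem covers the ball, the polydisc and, through their convex realizations, all bounded symmetric domains. The dimension is optimal when $D\ne\mathbb C^n$, since $D$ then carries a nonconstant bounded holomorphic function.

**Method.** Alarcón and Forstnerič [AF1] foliate the ball by complete discs. They twist a linear foliation by successive automorphisms so that whole cylinders of lines avoid given convex obstacles. We twist a hyperplane by successive automorphisms, and use their idea in two ways.

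First, we make cylinders of lines avoid obstacles of real codimension three, which need not be polynomially convex. Such cylinders provide the flows for an induction on dimension (§3). This lets us push the boundary of a convex piece of the hyperplane out of any ball (§4).

Second, their avoidance lemma, applied to many small balls in turn, gives control of a polynomial hull. We can then move all remaining intersections of the hyperplane with the ball into $D$ (§5).

Pushing boundaries to infinity is the method of Wold and Forstnerič–Wold [FW] for curves. Shears with high powers appear in work of Stensønes and Globevnik [Gl]. The comb in §3 was suggested by [AF2], and §4 uses Grauert's bump method.

## 2. Conventions and quoted results

All automorphisms are holomorphic. We write "$g\approx\mathrm{id}$ on $E$" if $g$ can be chosen arbitrarily close to the identity on the compact set $E$. "Near $E$" means on a fixed neighbourhood of $E$. If $g\approx\mathrm{id}$ near $E$, then also $g^{-1}\approx\mathrm{id}$ near $E$.

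We use the following standard facts about polynomial hulls $\widehat X$ of compact sets; see [St].

**(H1)** If $\widehat X$ lies in an open set $U$, then so does the hull of every compact set contained in a small enough neighbourhood of $X$.

**(H2)** If a disjoint union $X_1\cup X_2$ of compact sets is polynomially convex, then so are $X_1$ and $X_2$. So is $X_1'\cup X_2'$, for any polynomially convex $X_i'\subset X_i$. Consequently, if $X$ is polynomially convex and $x\notin X$, then $X\cup C$ is polynomially convex for every compact convex $C$ in a small neighbourhood of $x$. A union of two disjoint compact convex sets is polynomially convex.

**(H3)** If $T$ is polynomially convex and $X\subset V=\{F=0\}$ with $F$ entire, then $\widehat{T\cup X}\subset T\cup V$. To see this at $x\notin T\cup V$, use $Fq^N$, where $q$ is a polynomial with $q(x)=1>\max_T|q|$.

**(H4)** (Rossi's local maximum principle.) For compact $N$, the set $\widehat X\cap N$ lies in the hull of $(\widehat X\cap bN)\cup(X\cap N)$.

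In one variable we use Mergelyan's theorem and Hilbert's lemniscate theorem. The latter says that if $K\subset\mathbb C$ is compact with connected complement and $U\supset K$ is open, then some polynomial $p$ satisfies $|p|<1$ on $K$ and $|p|>1$ outside $U$.

We also quote three deeper results, for $\mathbb C^m$ with $m\ge2$.

**(AL) Andersén–Lempert theorem** ([FR]; [F1, §4.12]). Let $\varphi_t$, $0\le t\le1$, be a smooth isotopy of injective holomorphic maps on a neighbourhood of a compact set $X$, with $\varphi_0=\mathrm{id}$. If every $\varphi_t(X)$ is polynomially convex, then $\varphi_1$ is a uniform limit on $X$ of automorphisms.

**(E) Exposing points** ([DiFW, Theorem 1.3]; [DeFW, Theorem 1.1]). Let $A$ be compact and polynomially convex, and let $p$ be a smooth strictly pseudoconvex boundary point of $A$. Then some automorphism maps $p$ to $(1,0,\dots,0)$ and $A\setminus\{p\}$ into the open unit ball.

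**(S) Eliashberg's surrounding theorem** ([CE, §8.2]; see also Chapter 10 there). Let $\varphi$ be a smooth strictly plurisubharmonic exhaustion with regular values $a<a'$. Suppose $W=\{a\le\varphi\le a'\}$ contains exactly one critical point, which is nondegenerate. Let $\Delta\subset W$ be its stable disc for the gradient of $\varphi$ in the metric $i\partial\bar\partial\varphi$. Let $U$ be a neighbourhood of $\{\varphi=a\}\cup\Delta$ in $W$. Then there are a smooth function $\psi$ on $W$ and a number $a_1>a$ such that:

* $\psi=\varphi$ near $bW$ and outside $U$;
* $e^{\kappa\psi}$ is strictly plurisubharmonic for large $\kappa$;
* $\{\psi\le a_1\}\subset U$, and $\psi$ has no critical points in $\{\psi\ge a_1\}$.

## 3. Moving a cap off a thin set

Call a compact real-analytic subset $S\subset\mathbb C^m$, $m\ge2$, **thin** if it lies in the zero set of a nonzero entire function and contains no nonconstant holomorphic disc. Thinness is invariant under automorphisms. A thin set contains no open piece of a complex hypersurface, so $\dim_{\mathbb R}S\le2m-3$.

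Write points of $\mathbb C^m$ as $(c,u)\in\mathbb C\times\mathbb C^{m-1}$, and put $A_c=\{u:(c,u)\in A\}$. If $S$ is thin and $m\ge3$, then $S_c$ is thin for all $c$ outside a discrete set. An automorphism is *fibre-preserving* if it preserves the coordinate $c$.

**Proposition 2.** *Let $S\subset\mathbb C^m$ be thin, and let $A\subset\mathbb C^m$ and $E\subset\{\operatorname{Re}c\le0\}$ be compact. Assume that*
$$A_c\cap S_c=\emptyset\quad(\operatorname{Re}c\le0),\qquad \operatorname{conv}(A_c)\cap S_c=\emptyset\quad(\operatorname{Re}c=0).$$
*Then there is a fibre-preserving automorphism $g\approx\mathrm{id}$ on $E$ with $g(A)\cap S=\emptyset$.*

We prove this by induction on $m$, after two lemmas.

For a fixed compact set $E$, write $A\rightsquigarrow A'$ if, for every thin $S$ disjoint from $A$, there is an automorphism $g\approx\mathrm{id}$ on $E$ with $g(A')\cap S=\emptyset$. This relation is transitive: having chosen $g_1$, choose $g_2$ for the thin set $g_1^{-1}(S)$ and take $g_1\circ g_2$.

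**Lemma 3 (cylinders).** *Assume Proposition 2 in dimension $k\ge2$. Let $C\subset\mathbb C^k$ be a compact convex set disjoint from a thin set $S$. Then there are an automorphism $Z$ and an open cube $P\subset\mathbb C^{k-1}$ such that*
$$C\subset Z(\mathbb C\times P),\qquad Z(\mathbb C\times\overline P)\cap S=\emptyset.$$

*Proof.* Choose a compact convex polytope $E$, disjoint from $S$, with $C\subset\operatorname{int}E$. It is the intersection of a large cube $Q=Q_1\times\overline P$ with finitely many half-spaces. Each half-space is $\{\operatorname{Re}c\le0\}$ in suitable complex affine coordinates. Removing the half-spaces one at a time, Proposition 2 gives $E\rightsquigarrow Q$. So there is an automorphism $g$ with $g^{-1}(C)\subset\operatorname{int}Q$ and $Q\cap g^{-1}(S)=\emptyset$.

Now move the four sides of the square $Q_1$ outwards, one at a time, to obtain a rectangle $Q_1'$ containing the projection of $g^{-1}(S)$. Four applications of Proposition 2 give a fibre-preserving $g'\approx\mathrm{id}$ on $Q$ such that $g'(Q_1'\times\overline P)$ misses $g^{-1}(S)$. Then $g'(\mathbb C\times\overline P)$ misses it too. Take $Z=g\circ g'$. ∎

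**Lemma 4 (two shears).** *Let $k\ge2$ and $\pi(u)=(u_2,\dots,u_k)$. Let $A,S\subset\mathbb C\times\mathbb C^k$ be compact, with $|u_1|<M$ on $S$. Let $K\subset\mathbb C$ be compact with connected complement. Suppose that each $c\in bK$ satisfies at least one of the following:*

1. *$\pi(A_c)\cap\pi(S_c)=\emptyset$;*
2. *$\operatorname{Re}u_1>M$ on $A_c$.*

*Then there are polynomials $a,d$, arbitrarily small on $K$, such that*
$$\big(A_c+a(c)e_1+d(c)e_2\big)\cap S_c=\emptyset\qquad\text{for all }c\notin K.$$

*Proof.* Conditions 1 and 2 define open sets $U_1,U_2\subset\mathbb C$, over which $A$ misses $S$. Choose a nonconstant polynomial $p$ with $|p|<1$ on $K$ and $\{|p|\le1\}\subset K\cup U_1\cup U_2$. After a slight rescaling, $p$ has no critical point on $\Gamma=\{|p|=1\}$.

Cut $\Gamma$ into finitely many closed arcs, each contained in $U_1$ or $U_2$, with $p$ equal to a root of unity at every endpoint. Let $\Gamma_1$ be the union of the arcs contained in $U_1$, and $\Gamma_2$ the union of the others.

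Put $I=[1-\eta,1+\eta]$. For small $\eta$, identify $\{|p|\in I\}$ with $\Gamma\times I$ so that $p(x,r)=rp(x)$. We may assume $K\subset\{|p|<1-\eta\}$ and $\Gamma_i\times I\subset U_i$. Set
$$K'=\{|p|\le1-\eta\}\cup(\Gamma_1\times I).$$
Its complement is connected, because every point of the complement lies in, or is joined radially to, the connected set $\{|p|>1+\eta\}$.

Take $a=p^N$, where $N$ is a large multiple of the orders of the chosen roots of unity. We claim that:

* (i) $A_c+a(c)e_1$ misses $S_c$ for $c\in K'\setminus\operatorname{int}K$;
* (ii) $|u_1+a(c)|>M$ for $c\in bK'$ and $u\in A_c$.

Statement (i) holds on $\Gamma_1\times I$ by condition 1. It holds on $\{|p|\le1-\eta\}\setminus\operatorname{int}K$ because $a\to0$ uniformly there.

For (ii), note that $bK'$ is covered by three sets. On $\{|p|=1+\eta\}$ we have $|a|\to\infty$. On $\Gamma_2\times\{1-\eta\}$ we have $a\to0$ and condition 2. On $(\Gamma_1\cap\Gamma_2)\times I$ we have $a>0$ and condition 2.

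Fix $N$. Then (ii) holds for all $c$ in an open neighbourhood $V$ of $bK'$. Choose a polynomial $q$ with $|q|<1$ on $K'$ and $|q|>1$ outside $K'\cup V$, and let $d$ be a high power of $q$. Over $V$, the translated set and $S$ have different first coordinates. Over $K'\setminus\operatorname{int}K$, statement (i) persists. On the rest of the compact projection of $A$ outside $K$, the function $|d|$ is uniformly large. ∎

### Proof of Proposition 2

For each $c_0\in i\mathbb R$, compactness gives a compact convex set $C$ with nonempty interior such that
$$A_c\subset C,\qquad C\cap S_c=\emptyset\qquad\text{for all $c$ near }c_0.\tag{1}$$
If $A_{c_0}$ is empty, any small ball missing $S_{c_0}$ will do. Hence the hypotheses persist when the line $\operatorname{Re}c=0$ is moved slightly to the right, and we may put this line in general position.

Identify $\mathbb C$ with $\mathbb R^2$. Let $Q=[-R,R]^2$ contain the projections of $A$, $S$ and $E$ in its interior, and put $Q^-=Q\cap\{\operatorname{Re}c\le0\}$.

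We shall use Mergelyan's theorem in the following form. Suppose $K$ is compact with connected complement and $h_c(u)=\lambda(c)u+\nu(c)$, where $\log\lambda$ and $\nu$ are continuous on $K$ and holomorphic in its interior. Then $h(c,u)=(c,h_c(u))$ is approximable on compact subsets of $K\times\mathbb C^{m-1}$ by automorphisms $(c,e^{\alpha(c)}u+\beta(c))$, with $\alpha$ and $\beta$ polynomial.

**The case $m=2$.** The set $S$ and its projection are compact subanalytic sets of dimension at most one. By cell decomposition and general position, we may assume that the projection meets a strip $0\le\operatorname{Re}c\le2\delta$ in finitely many disjoint $C^1$ graphs $\gamma_j(x)=x+iy_j(x)$. We may also assume that the fibres $S_c$ over this strip are finite. Decrease $\delta$ so that (1) holds along $\gamma_j([0,\delta])$ with a single set $C_j$.

Put $c_j=\gamma_j(\delta)$ and
$$\Sigma_j=\{0\}\cup\{e^{(1+iy_j'(\delta))s}:s\in\mathbb R\}.$$
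The set $S_{c_j}-\Sigma_j$ is closed and has measure zero. Choose $p_j\in C_j$ outside it.

Define $h_c=\mathrm{id}$ on $Q^-$. On $\gamma_j([0,\delta])$ define $h_c(u)=\lambda(c)u+(1-\lambda(c))p_j$, where $\lambda$ decreases from $1$ to a very small positive number. Mergelyan approximation gives a fibre-preserving automorphism $h\approx\mathrm{id}$ on $E$ such that $A'=h(A)$ satisfies
$$A'\cap S\cap\{\operatorname{Re}c\le\delta\}=\emptyset,\qquad (A'_{c_j}+\Sigma_j)\cap S_{c_j}=\emptyset.\tag{2}$$

Let $a_N(c)=e^{N(c-\delta)}$. By Dirichlet's approximation theorem, we can let $N\to\infty$ along a sequence on which $e^{iNy_j(\delta)}\to1$ for every $j$. The shears $(c,u)\mapsto(c,u+a_N(c))$ tend to the identity on $h(E)$. We claim that they eventually move $A'$ off $S$.

Otherwise there are $(\zeta_N,u_N)\in A'$ with $(\zeta_N,u_N+a_N(\zeta_N))\in S$. Pass to a subsequence on which $\zeta_N\to\zeta$, $u_N\to u$ and $a_N(\zeta_N)\to\alpha$. Then $\operatorname{Re}\zeta\le\delta$, so $\alpha\ne0$ by (2). Thus $N(\operatorname{Re}\zeta_N-\delta)$ tends to some $s\in\mathbb R$. It follows that $\zeta=c_j$ for some $j$, and that $\zeta_N\in\gamma_j$ for large $N$. Hence $\alpha=e^{(1+iy_j'(\delta))s}\in\Sigma_j$, contradicting (2).

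**The inductive step.** Let $k=m-1\ge2$. We may assume that $S_c$ is thin for all $c\in i\mathbb R$.

*Step 1: cylinders.* Apply Lemma 3 to the sets in (1). A closed cylinder missing $S_{c_0}$ also misses $S_c$ for $c$ near $c_0$. By compactness we obtain a partition $-R=t_0<\dots<t_J=R$, a number $\delta>0$, compact convex sets $C_j$, and open cylinders $W_j=Z_j(\mathbb C\times P_j)$ such that
$$A_c\subset C_j\subset W_j,\qquad W_j\cap S_c=\emptyset\qquad\text{for }c\in N_j:=[0,\delta]\times[t_{j-1},t_j].$$
Take $4\delta<\min_j(t_j-t_{j-1})$. Choose $M_j$ with $|(Z_j^{-1}u)_1|<M_j$ for all $(c,u)\in S$, and set
$$F_j=\{u:\operatorname{Re}(Z_j^{-1}u)_1>M_j\}.$$
The connected open set $W_j$ meets $F_j$.

*Step 2: a comb.* For $0<j<J$ put
$$\sigma_j=[0,\delta]\times\{t_j\},\qquad\Pi_j=[\delta,R]\times[t_j-\delta,t_j+\delta].$$
Let $K=Q^-\cup\bigcup_j(\sigma_j\cup\Pi_j)$. For $1\le j\le J$ let
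$$G_j=\{c\in Q\setminus K:t_{j-1}\le\operatorname{Im}c\le t_j\},\qquad K_j=Q\setminus G_j.$$
The sets $K$ and $K_j$ are compact with connected complements, and $bK_j\subset bQ\cup(K\cap\overline G_j)$.

We construct a fibre-preserving automorphism $h\approx\mathrm{id}$ on $E$ such that:

* (a) $h(A)$ misses $S$ over $K$;
* (b) $h_c(A_c)\subset W_j$ for $c\in K\cap N_j$;
* (c) $h_c(A_c)\subset F_j$ for $c$ on the bottom side of $\Pi_j$ and on the top side of $\Pi_{j-1}$, whenever these rectangles are defined.

The sets in (b) and (c) cover $K\cap\overline G_j$. All three conditions are stable under small perturbations.

Choose a continuous map $b_j$ into $\mathbb C^k$ on the arc formed by the bottom, left and top sides of $\Pi_j$, with values:

* in $F_j$ on the bottom side, and in $W_j$ on the lower half of the left side;
* in $C_j\cap C_{j+1}$ at the midpoint $\delta+it_j$;
* in $W_{j+1}$ on the upper half of the left side, and in $F_{j+1}$ on the top side.

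If $C_j\cap C_{j+1}=\emptyset$, then $A_c$ is empty for all $c$ in a small neighbourhood of $\sigma_j$. In that case we impose no conditions in this neighbourhood.

Approximate $b_j$ by a polynomial map, still called $b_j$. The set $\{u-b_j(c):(c,u)\in S\}$ has measure zero in $\mathbb C^k$, because $\dim S\le2k-1$. After adding a small generic constant, the graph of $b_j$ therefore misses $S$. If these changes are small, the open conditions above persist. Moreover, when $C_j\cap C_{j+1}\neq\emptyset$, the convex hull of this set and the point $p_j=b_j(\delta+it_j)$ lies in $W_j\cap W_{j+1}$.

Let $\lambda$ decrease from $1$ to $\tau>0$ along each $\sigma_j$, and define
$$h_c(u)=\begin{cases}u,&c\in Q^-,\\ \lambda(c)u+(1-\lambda(c))p_j,&c\in\sigma_j,\\ \tau u+(1-\tau)b_j(c),&c\in\Pi_j.\end{cases}$$
For small $\tau$, conditions (a)–(c) hold. Mergelyan approximation on $K$ gives the required automorphism $h$.

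*Step 3: filling the gaps.* For $j=1,\dots,J$ in turn, apply Lemma 4 to $K_j$ and the current image of $A$, using the fibre coordinates $Z_j^{-1}u$. Condition (b) gives condition 1 of that lemma, and (c) gives condition 2. Over $bQ$ the fibres are empty.

We obtain a fibre-preserving automorphism $g_j$ that moves the image of $A$ off $S$ over $G_j$. It is arbitrarily close to the identity on any given compact subset of $K_j\times\mathbb C^k$. It therefore preserves (a)–(c), and also the avoidance already achieved over the compact set $K\cup G_1\cup\dots\cup G_{j-1}\subset K_j$. The automorphism $g=g_J\circ\dots\circ g_1\circ h$ proves the proposition. ∎

## 4. Pushing out the boundary of a convex hypersurface

**Lemma 5.** *Let $\varphi$ be a smooth strictly plurisubharmonic exhaustion of $\mathbb C^m$, $m\ge2$, with no critical values in $[a,b]$. Put $A_t=\{\varphi\le t\}$. For every compact $E\subset\{\varphi<a\}$ we have $A_a\rightsquigarrow A_b$.*

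*Proof.* By transitivity and compactness, it suffices to find for each $t\in[a,b]$ a number $\delta>0$ with $A_{t-\delta}\rightsquigarrow A_{t+\delta}$.

The set $A_t$ is polynomially convex. Given $p\in bA_t$, use (E) to choose global coordinates $(c,u)$ in which $A_t$ lies in the closed unit ball and $p=(1,0)$. Then $bA_t$ is strongly convex at $p$. So for large $\kappa$, the real Hessian of $e^{\kappa\varphi}$ is positive definite on a small closed ball $U$ about $p$. Choose $\eta>0$ with
$$A_t\cap\{\operatorname{Re}c\ge1-\eta\}\subset\operatorname{int}U,\qquad E\subset\{\operatorname{Re}c<1-\eta\}.$$
If $\varphi'-\varphi$ is small in the $C^2$ norm, then the cap $\{\varphi'\le t\}\cap\{\operatorname{Re}c\ge1-\eta\}$ lies in $U$ and is convex.

Cover $bA_t$ by finitely many of the sets $\operatorname{int}U\cap\{\operatorname{Re}c>1-\eta\}$, say $V_1,\dots,V_q$. Choose smooth functions $\chi_i\ge0$ with compact support in $V_i$ and $\sum\chi_i=1$ near $bA_t$. Put
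$$B_i=\{\varphi+\delta-2\delta(\chi_1+\dots+\chi_i)\le t\}.$$
For small $\delta$ we have $B_0=A_{t-\delta}$ and $B_q\supset A_{t+\delta}$. In the $i$-th coordinates, $B_i$ and $B_{i-1}$ agree on $\{\operatorname{Re}c\le1-\eta\}$, and the fibres of $B_i$ over $\operatorname{Re}c=1-\eta$ are convex. Proposition 2 gives $B_{i-1}\rightsquigarrow B_i$. ∎

From now on, write points of $\mathbb C^{n+1}$ as $(z,w)$. Put $\iota(z)=(z,0)$ and $H=\iota(\mathbb C^n)$.

**Lemma 6.** *Let $L\subset\mathbb C^{n+1}$ be compact and polynomially convex. Let $K\subset\mathbb C^n$ be a nonempty compact convex set containing $\iota^{-1}(L)$, and let $D\supset K$ be open. There is a real-analytic strictly plurisubharmonic exhaustion $\rho$ of $\mathbb C^{n+1}$ such that:*

* *$\rho<1/2$ on $L\cup\iota(K)$;*
* *$\rho\circ\iota$ is convex and $\{\rho\circ\iota\le1\}\subset D$;*
* *$\partial\rho/\partial w=0$ on $H$.*

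*Moreover, $L\cup\iota(K)$ is polynomially convex.*

*Proof.* Choose complex affine functions $\ell_1,\dots,\ell_q$ on $\mathbb C^n$ such that $\operatorname{Re}\ell_i<0$ on $K$ and $\{\max_i\operatorname{Re}\ell_i\le0\}$ is a compact subset of $D$. Take a Stein neighbourhood $U$ of $L$ so small that every $\operatorname{Re}\ell_i$ is negative on $\iota^{-1}(U)$.

The map
$$\mathcal O(U)\to\mathcal O(U\cap H)^2,\qquad F\mapsto(F|_H,\partial_wF|_H),$$
is surjective by Cartan's extension theorem, and hence open. Since $(e^{N\ell_i},0)\to0$ as $N\to\infty$, these pairs have preimages tending to zero. The preimages have the form
$$F_i=e^{N\ell_i(z)}+w^2b_i,\qquad b_i\in\mathcal O(U).$$
Take $N$ large, and use the Oka–Weil theorem on $L$ to replace each $b_i$ by a polynomial. For small $\varepsilon>0$, the function
$$\rho=\sum_i|F_i|^2+\varepsilon(|z|^2+|w|^2)$$
has the three stated properties.

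The hull of $L\cup\iota(K)$ lies in $\{\rho\le1\}$, and in $L\cup H$ by (H3). Hence it lies in $L\cup\iota(D)$. Since $D\supset K$ was arbitrary, the last assertion follows. ∎

**Proposition 7.** *Let $L,K,D$ be as in Lemma 6, and let $T\subset\mathbb C^{n+1}$ be compact. There are a compact convex set $B\subset D$ with $K\subset\operatorname{int}B$, and an automorphism $g\approx\mathrm{id}$ near $L\cup\iota(K)$, such that $g(T)\cap\iota(bB)=\emptyset$.*

*Proof.* Take $\rho$ from Lemma 6 and put
$$B=\{\rho\circ\iota\le1\},\qquad S=\iota(bB)=H\cap\{\rho=1\},\qquad Y=H\cap\{\rho\ge1\}.$$
The set $S$ is thin, since $\rho$ is strictly plurisubharmonic and constant on it. By convexity, $\rho$ has no critical points on $Y$. Let $E\subset\{\rho<1/2\}$ be a compact neighbourhood of $L\cup\iota(K)$.

Consider smooth strictly plurisubharmonic exhaustions $\varphi$, together with regular values $a<b$, satisfying the following conditions:

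1. $E\subset\{\varphi<a\}$, $Y\subset\{\varphi>a\}$ and $T\subset\{\varphi\le b\}$.
2. Near $Y$ we have $\varphi=\chi\circ\rho$, where $\chi'>0$.
3. The critical points in $\{a\le\varphi\le b\}$ are nondegenerate and have distinct values.

A small perturbation of $\rho$, supported away from $Y$, gives such a triple $(\varphi,a,b)$. Choose a triple with the fewest critical points in $\{a\le\varphi\le b\}$. We claim that there are none.

On a neighbourhood of $Y$ in $H$ we have $\varphi_w=0$, and hence $\varphi_{w\bar z_j}=0$. So the gradient of $\varphi$ in the metric $i\partial\bar\partial\varphi$ is tangent to $H$ there, and $\rho$ increases along it. Thus $Y$ is invariant under the forward gradient flow. Since $Y$ is closed and contains no critical point, it meets no stable manifold.

Suppose there is a critical point in $\{a\le\varphi\le b\}$. Apply (S) to the lowest one, with $a'<b$. Its stable disc misses $Y$, so we can choose $U$ with closure disjoint from $Y$ and from $\{\varphi=a'\}$. Extend the resulting function $\psi$ by $\varphi$. For large $\kappa$, the triple $(e^{\kappa\psi},e^{\kappa a_1},e^{\kappa b})$ satisfies conditions 1–3 and has one critical point fewer. This proves the claim.

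Now $S$ misses $\{\varphi\le a\}$, so Lemma 5 provides $g$. ∎

## 5. The remaining intersections

The set $g(T)$ in Proposition 7 may still meet $H$ outside $\iota(B)$. We first separate these intersections polynomially from $B$, and then move them into $D$.

**Lemma 8.** *Let $L\subset T$ be compact polynomially convex sets in $\mathbb C^{n+1}$. Let $B\subset\mathbb C^n$ be compact and convex with nonempty interior. Suppose that $\iota^{-1}(L)\subset B$ and $T\cap\iota(bB)=\emptyset$. Then there is an automorphism $\theta\approx\mathrm{id}$ near $L\cup\iota(B)$ such that*
$$(\theta\circ\iota)^{-1}(T)\subset B\cup Z,$$
*where $Z$ is a compact set disjoint from $B$ and $B\cup Z$ is polynomially convex.*

*Proof.* Assume $0\in\operatorname{int}B$, and let $\mu$ be the Minkowski functional of $B$. Choose $\delta>0$ so small that $T$ misses
$$N=\{(z,w):1\le\mu(z)\le1+3\delta,\ |w|\le\delta\}.$$
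Let $\Sigma$ be the part of $N$ where $|w|=\delta$ or $\mu(z)=1+3\delta$. Put
$$X=\iota(B),\qquad F=L\cup\iota((1+2\delta)B).$$
The set $F$ misses $\Sigma$, and it is polynomially convex by Lemma 6. Choose a compact polynomially convex neighbourhood $F'$ of $F$ that misses $\Sigma$. By (H2), we can cover $\Sigma$ by closed balls $C_1,\dots,C_r$, disjoint from $F'\cup T$, such that each $F'\cup C_i$ is polynomially convex.

Starting with $\theta_0=\mathrm{id}$, we construct automorphisms $\theta_i\approx\mathrm{id}$ near $F$ such that the hull of $T\cup\theta_i(X)$ misses $C_1,\dots,C_i$. The step follows [AF1, Lemma 2].

Shrink $C_i$ towards an interior point that is not on $\theta_{i-1}(H)$, keeping $F'$ fixed. By (H2) and (AL), there is an automorphism $\alpha\approx\mathrm{id}$ on $F'$ with $\alpha(C_i)\cap\theta_{i-1}(H)=\emptyset$. Put $\theta_i=\alpha^{-1}\circ\theta_{i-1}$. Then $\theta_i(H)$ misses $C_i$, so the hull of $T\cup\theta_i(X)$ misses $C_i$ by (H3). If the approximation is close enough, (H1) shows that the hull still misses the earlier balls.

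Let $\theta=\theta_r$, and let $W$ be the hull of $T\cup\theta(X)$. Then $W\cap\Sigma=\emptyset$, so $W\cap bN\subset\{\mu=1\}$. We may assume that $\theta(X)$ lies in the convex set $\{\mu(z)<1+\delta/2\}$. By (H4),
$$W\cap N\subset\{\mu(z)<1+\delta/2\}.$$
If $\theta$ is close enough to the identity on $F$, it follows that $\theta\circ\iota$ maps $\{\mu=1+\delta\}$ into the complement of $W$. It also maps $\{1\le\mu\le1+\delta\}$ into the complement of $T$.

The compact set $W_0=(\theta\circ\iota)^{-1}(W)$ is polynomially convex, contains $B$, and misses $\{\mu=1+\delta\}$. Put $Z=W_0\cap\{\mu>1+\delta\}$. Then $B\cup Z$ contains $(\theta\circ\iota)^{-1}(T)$, and it is polynomially convex by (H2). ∎

**Lemma 9.** *Let $n\ge2$. Let $B\subset\mathbb C^n$ be compact and convex, and let $Z$ be a compact set disjoint from $B$ such that $B\cup Z$ is polynomially convex. For every open $D\supset B$ there is an automorphism $\beta\approx\mathrm{id}$ near $B$ with $\beta(Z)\subset D$.*

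*Proof.* By (H1) and (H2), there is a compact convex neighbourhood $B'\subset D$ of $B$, disjoint from $Z$, with $B'\cup Z$ polynomially convex. Assume $0\in\operatorname{int}B'$. Choose a closed ball $C_0$ containing $Z$ in its interior.

The complement of the polynomially convex set $Z$ is connected. So it contains a smooth path $q(s)$ from $0$ to a point $q\notin C_0$. For small $\lambda>0$, every set $q(s)+\lambda B'$ misses $Z$ and has polynomially convex union with it, by (H2). Also $q+\lambda B'$ misses $C_0$.

Shrink $B'$ to $\lambda B'$ and translate it along the path, keeping $Z$ fixed. By (AL), some automorphism $\alpha$ approximates $z\mapsto q+\lambda z$ on $B'$ and the identity on $Z$. Then $\beta_1=\lambda^{-1}(\alpha-q)\approx\mathrm{id}$ on $B'$. It maps $Z$ into the ball $C=\lambda^{-1}(C_0-q)$, which is disjoint from $B'$.

Next shrink $C$ and move it through the complement of $B'$ into $D\setminus B'$. By (H2) and (AL), there is an automorphism $\beta_2\approx\mathrm{id}$ on $B'$ with $\beta_2(C)\subset D$. Take $\beta=\beta_2\circ\beta_1$. ∎

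## 6. Proof of Theorem 1

Call an embedding $f:\mathbb C^n\to\mathbb C^{n+1}$ *straight* if $f=\Phi\circ\iota$ for some automorphism $\Phi$.

**Proposition 10.** *Let $f$ be straight, and let $L\subset L'$ be closed balls in $\mathbb C^{n+1}$. Let $K\subset D$ be a nonempty compact convex set with $f^{-1}(L)\subset\operatorname{int}K$. Then there is a straight embedding $\tilde f$, arbitrarily close to $f$ on $K$, such that*
$$\tilde f^{-1}(L)\subset\operatorname{int}K,\qquad\tilde f^{-1}(L')\subset D.$$

*Proof.* Write $f=\Phi\circ\iota$. Apply Proposition 7 to $\Phi^{-1}(L)$, $K$, $D$ and $T=\Phi^{-1}(L')$, obtaining $B$ and $g$. Put $\Phi_1=\Phi\circ g^{-1}$. Then $\Phi_1^{-1}(L')$ misses $\iota(bB)$.

The compact set $\Phi^{-1}(L)$ has positive distance from the closed set $\iota(\mathbb C^n\setminus\operatorname{int}K)$. So a close enough approximation ensures $(\Phi_1\circ\iota)^{-1}(L)\subset\operatorname{int}K$.

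Apply Lemma 8 to $\Phi_1^{-1}(L)\subset\Phi_1^{-1}(L')$ and $B$. The straight embedding $f^*=\Phi_1\circ\theta\circ\iota$ is close to $f$ on $K$ and satisfies
$$(f^*)^{-1}(L)\subset\operatorname{int}K,\qquad(f^*)^{-1}(L')\subset B\cup Z.$$

Finally, take $\beta$ from Lemma 9 and put $\tilde f=f^*\circ\beta^{-1}$. This embedding is straight, because $\iota\circ\beta^{-1}=(\beta^{-1}\times\mathrm{id})\circ\iota$. We have $\beta(Z)\subset D$, so all requirements hold once $\beta$ is close enough to the identity near $B$. ∎

Now let $K_0\subset D$ be any compact convex set with an interior point $z_0$, and let $f_0=\iota$. Take closed balls $L_j$ centred at $\iota(z_0)$, with radii $r_j\uparrow\infty$. Choose $r_0$ so small that $f_0^{-1}(L_0)\subset\operatorname{int}K_0$.

Proposition 10 inductively gives straight embeddings $f_j$ and compact convex sets $K_j\subset D$ such that
$$\sup_{K_j}|f_{j+1}-f_j|<\varepsilon_j,\qquad f_{j+1}^{-1}(L_j)\subset\operatorname{int}K_j,\qquad K_j\cup f_{j+1}^{-1}(L_{j+1})\subset\operatorname{int}K_{j+1}.$$
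Here $K_{j+1}$ is chosen after $f_{j+1}$. This is possible because $f_{j+1}^{-1}(L_{j+1})$ is a compact subset of the convex domain $D$. We also arrange that the $K_j$ exhaust $D$.

Take $\varepsilon_0<1/2$. For $j\ge1$, choose $\varepsilon_j<\varepsilon_{j-1}/2$ so small that every holomorphic map within $2\varepsilon_j$ of $f_j$ on $K_j$ is an injective immersion on $K_{j-1}$.

The sequence converges locally uniformly on $D$ to a holomorphic map $f$ with $|f-f_j|<2\varepsilon_j$ on $K_j$. Hence $f$ is an injective immersion. If $z\in K_{j+1}\setminus K_j$, then $f_{j+1}(z)\notin L_j$, so
$$|f(z)-\iota(z_0)|>r_j-1.$$
Thus $f:D\to\mathbb C^{n+1}$ is proper. It is within $2\varepsilon_0$ of $\iota$ on $K_0$, where $K_0$ and $\varepsilon_0$ were arbitrary. This proves Theorem 1. ∎
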